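\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bu}{\mathbf u}
\newcommand{\bA}{\mathbf A}
\newcommand{\bV}{\mathbf V}
\newcommand{\bF}{\mathbf F}
\newcommand{\bff}{\mathbf f}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The planar $p$-Laplace system]{Optimal regularity and unique continuation\\ for the planar $p$-Laplace system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical points of a non-constant solution to the homogeneous $p$-Laplace system in the plane are shown to be isolated and of finite order, for every $p\in(1,\infty)$ and any number of components. The optimal regularity of solutions is determined. The sharp exponent for the gradient is $6/(p+\sqrt{p^2+12p-12})$, which for $p\ne2$ is strictly smaller than the exponent found by Iwaniec and Manfredi for a single equation. Consequences include strong unique continuation, a sharp Liouville theorem, Schauder estimates for data in divergence form in an optimal range of exponents, and $C^{p'}$ regularity for planar systems with bounded right-hand side.
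\end{abstract}

\maketitle

\section{Introduction and main results}

We are concerned with local weak solutions $\bu\in W^{1,p}_{\rm loc}(\Omega;\R^N)$ to the system
\begin{equation}\label{sys}
-\dv(|\nabla\bu|^{p-2}\nabla\bu)=-\dv\bF\qquad\text{in }\Omega,
\end{equation}
where $\Omega$ is a connected open set in $\R^2$, $p\in(1,\infty)$, $N\ge1$ and $\bF\in L^{p'}_{\rm loc}(\Omega;\R^{N\times2})$. Solutions with $\bF=0$ are called $p$-harmonic maps. We write
\[
\bA(\xi)=|\xi|^{p-2}\xi,\qquad \bV(\xi)=|\xi|^{\frac{p-2}2}\xi\qquad\text{for }\xi\in\R^{N\times2}.
\]

Estimates for \eqref{sys} are usually obtained by comparison with $p$-harmonic maps. This is the case for the Campanato estimates of \cite{DKS} and the pointwise gradient estimates of \cite{BCDKS}, on which the potential and oscillation estimates of Cianchi and Schwarzacher \cite{CS} are built. In this theory the stress $\bA(\nabla\bu)$ inherits the smoothness of $\bF$ only up to a small, unspecified order. The limitation comes from the H\"older exponent of the gradient of $p$-harmonic maps, which is all that the classical results of \cite{Uh,To,AF,Ha} provide. The optimal exponent, and the nature of the critical set where it is attained, are thus basic questions.

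For a single equation in the plane they were settled in the 1980s. The complex gradient of a $p$-harmonic function is quasiregular, so its zeros are isolated \cite{BI,Al,Man}, and the hodograph transform yields the optimal regularity \cite{IM,Ar}. This planar theory underlies the $C^{p'}$ theorem of \cite{ATU}, the higher order estimates for data in divergence form of \cite{BDW}, and the unique continuation results of \cite{Me}. Recent progress on scalar equations in higher dimensions can be found in \cite{LL,MWZ,DKM}. Quasiregular mappings and the hodograph transform are not available in this form when $N\ge2$. Jacobians of planar $p$-harmonic maps are studied in \cite{IKO}, but, to our knowledge, neither unique continuation nor the optimal regularity was known for systems, even in the plane.

We answer both questions in the plane, for every $p$ and $N$. Let $\alpha_p$ be the positive root of the equation $(1+\alpha)(1+(p-1)\alpha)=4$, and set
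\begin{equation}\label{exponents}
\alpha_p=\frac{6}{p+\sqrt{p^2+12p-12}},\qquad \beta_p=(p-1)\alpha_p,\qquad \gamma_p=\frac p2\,\alpha_p .
\end{equation}
One has $\beta_p=\alpha_{p'}$. If $p>2$, then $0<\alpha_p<1<\beta_p<3$, and $1<\gamma_p<\frac32$ for every $p\ne2$. Our main result is the following.

\begin{theorem}\label{main}
Let $N\ge1$ and $p\in(1,\infty)$, and let $\bu$ be a non-constant $p$-harmonic map in a connected open set $\Omega\subset\R^2$. Then the zeros of $\nabla\bu$ are isolated. If $x_0$ is one of them, there exist positive constants $c$, $C$, $M$ and $C_j$ such that
\begin{equation}\label{main1}
c|x-x_0|^{M}\le|\nabla\bu(x)|\le C|x-x_0|^{\alpha_p}
\end{equation}
and
\begin{equation}\label{main2}
|\nabla^{j+1}\bu(x)|\le C_j|x-x_0|^{-j}|\nabla\bu(x)|\qquad\text{for } j\ge1,
\end{equation}
for every $x$ in a punctured neighborhood of $x_0$.
\end{theorem}

For $s>0$ we denote by $C^s$ the space $C^{j,\vartheta}$, where $j$ is an integer, $\vartheta\in(0,1]$ and $j+\vartheta=s$.

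\begin{corollary}\label{cor}
Let $\bu$ be a $p$-harmonic map in $\Omega\subset\R^2$.
\par\noindent{\rm (i)} If $\bu-\bu(x_0)$ vanishes to infinite order at some $x_0\in\Omega$, then $\bu$ is constant.
\par\noindent{\rm (ii)} One has
\[
\nabla\bu\in C^{\alpha_p}_{\rm loc}(\Omega),\qquad \bA(\nabla\bu)\in C^{\beta_p}_{\rm loc}(\Omega),\qquad \bV(\nabla\bu)\in C^{\gamma_p}_{\rm loc}(\Omega).
\]
If $N\ge2$ and $p\ne2$, none of these exponents can be increased.
\end{corollary}

\begin{remark}
The extremal map is given, in polar coordinates, by
\begin{equation}\label{extremal}
\bu=r^{1+\alpha_p}(\cos2\theta,\sin2\theta,0,\dots,0).
\end{equation}
For $N=1$ the optimal exponent of the gradient is $1/\beta_p$, see \cite{IM}. This is strictly larger than $\alpha_p$ if $p\neq2$. As $p\to\infty$ it tends to $\frac13$, whereas $\alpha_p\sim\frac3p$. Systems are therefore less regular than equations. Nevertheless $\bV(\nabla\bu)$ is always of class $C^1$, and so are $\bA(\nabla\bu)$ for $p\ge2$ and $\nabla\bu$ for $p\le2$. This confirms, in the plane, the regularity conjectured in \cite{BDW}.
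\end{remark}

\begin{remark}
By \eqref{main1} and \eqref{main2}, $|\nabla\bu|^{s-2}|\nabla^2\bu|^2$ is locally integrable for every $s>0$. In particular, both $\nabla\bu$ and $\bA(\nabla\bu)$ belong to $W^{1,2}_{\rm loc}(\Omega)$ for every $p>1$. For the stress of a system, this is known in any dimension if $p>4-2\sqrt2$, see \cite{BCDM}.
\end{remark}

The constants in Theorem \ref{main} depend on $\bu$. Uniform estimates will be deduced from the next result, which is sharp for $N\ge2$ by \eqref{extremal}.

\begin{theorem}\label{liouville}
Let $N\ge1$ and $p\in(1,\infty)$. If $\bu$ is a $p$-harmonic map in $\R^2$, and $|\nabla\bu(x)|\le C(1+|x|)^{\alpha}$ for some $\alpha<\alpha_p$, then $\bu$ is affine.
\end{theorem}

We can now specify how much smoothness passes from $\bF$ to the stress. Here $[\,\cdot\,]_{\beta;B}$ stands for the H\"older seminorm in a disc $B$, and $\langle\,\cdot\,\rangle_B$ for the mean value.

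\begin{theorem}\label{schauder}
Let $N\ge1$, $p\in(1,\infty)$ and $0<\beta<\min\{1,\beta_p\}$. Assume that $\bF\in C^{\beta}_{\rm loc}(\Omega)$, and let $\bu$ be a local weak solution to \eqref{sys}. Then $\bA(\nabla\bu)\in C^{\beta}_{\rm loc}(\Omega)$, and there exists $C=C(N,p,\beta)$ such that
\begin{equation}\label{sch}
[\bA(\nabla\bu)]_{\beta;B_R}\le C[\bF]_{\beta;B_{2R}}+CR^{-\beta}\big\langle|\bA(\nabla\bu)-\langle\bA(\nabla\bu)\rangle_{B_{2R}}|\big\rangle_{B_{2R}}
\end{equation}
whenever $B_{2R}\Subset\Omega$.
\end{theorem}

Thus, if $p\ge2$, every $\beta\in(0,1)$ is admissible, as for the Laplacian. If $p<2$ and $N\geq2$, the conclusion fails for every $\beta>\beta_p$, even when $\bF=0$. All our results are two-dimensional, and our method gives no information on the corresponding questions in higher dimensions.

Theorems \ref{main} and \ref{liouville} are proved in Section \ref{proofs}. Each scalar projection of the complex gradient of $\bu$, suitably weighted, is a generalized analytic function in the sense of \cite{Ve}, so its zeros have positive index. We average over all projections, as in Cartan's identity of value distribution theory \cite{Hay}. This produces an explicit vector field with nonnegative divergence, which replaces the equation satisfied by $\log|\nabla\bu|$ in the scalar case \cite{Al}. Together with the equation for the Hopf differential, it gives energy estimates for $\log|\nabla\bu|$. The sharp exponent comes from a pointwise inequality that differs from the desired bound by divergence terms, in the spirit of the free Lagrangians of \cite{IO}. Section \ref{norms} contains the proof of Theorem \ref{schauder} and two further estimates, obtained by the scaling method of \cite{Si}.

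\section{Proofs of Theorems \ref{main} and \ref{liouville}}\label{proofs}

All the results are classical for $p=2$. We assume from now on that $p\ne2$, and set
\[
\kappa=\frac{p-2}p\in(-1,1).
\]
The exponent $\gamma_p$ is then the positive root of
\begin{equation}\label{gam}
(1+\gamma)^2-\kappa^2\gamma^2=4 .
\end{equation}

We begin with an algebraic lemma. Given $L\ge2$, let
\[
\Gamma(\tau)=\min\Big\{L,\frac{1+\tau^2}{1-\tau^2}\Big\}\qquad\text{for }\tau\in[0,1].
\]
For $|\rho|\le1$, $|k|\le|\kappa|$ and $x,y\in\R$, define $j=(1+k\rho)x-y$ and
\begin{equation}\label{Q}
Q(\rho,k;x,y)=(x-y)j+\Gamma(|\rho|)\Big(y^2+\frac{1-\rho^2}{1+\rho^2}\,k\rho\,xy\Big).
\end{equation}

\begin{lemma}\label{alg}
If $L$ is large enough, depending on $p$, the following holds.
\par\noindent{\rm (i)} There exists $c=c(p)>0$ such that $Q\ge c(x^2+y^2)$.
\par\noindent{\rm (ii)} There exist constants $\Lambda>\gamma_p$ and $\mu\in\R$, and a continuous function $\phi$ on $[0,1]$, such that, for $k=\kappa$ and every $s\in\R$,
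\begin{equation}\label{cal}
Q-\Lambda js+(\Lambda-\gamma_p)s^2+\mu\big[2\rho(j+s)+\kappa(1-\rho^2)x\big]s+\phi(|\rho|)\,ys\ge0 .
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Set $a=1+k\rho$, so that $a\ge1-|\kappa|$. If $\Gamma(|\rho|)<L$, then
\begin{equation}\label{Q1}
Q=ax^2-2xy+\frac{2y^2}{1-\rho^2}=\frac{j^2}a+Dy^2,\qquad\text{where } D=\frac2{1-\rho^2}-\frac1a .
\end{equation}
If $\Gamma(|\rho|)=L$, then $|\rho|\ge\frac12$ and
\begin{equation}\label{Q2}
Q\ge ax^2-3|xy|+Ly^2,\qquad\text{with equality when }y=0.
\end{equation}

\emph{Part (i).} In case \eqref{Q1}, minimizing in $y$ yields
\[
Q\ge\tfrac12(1+2k\rho+\rho^2)x^2\ge\tfrac12(1-\kappa^2)x^2.
\]
Moreover, $Q\ge y^2-x^2$. These two bounds give the claim, and also show that $D>0$. In case \eqref{Q2} it suffices to take $L$ large.

\emph{Part (ii).} Changing the signs of $\kappa$, $\rho$ and $\mu$ leaves \eqref{cal} unchanged, so we may assume that $\kappa>0$. Write $\gamma=\gamma_p$, and define $t\in(0,\frac13)$ by $\kappa=4t/(1+3t^2)$. By \eqref{gam},
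\[
\gamma=\frac{1+3t^2}{1-t^2}\in\big(1,\tfrac32\big),\qquad \gamma(1-\kappa t)=1 .
\]
Choose
\[
\mu=\frac{\kappa\gamma^2}{6-2\gamma},\qquad \Lambda=2\gamma+2\mu t,\qquad \phi(\tau)=-\mu\kappa\,\frac{1-\tau^2}{1-\kappa\tau},
\]
and note that $0<\mu\le\kappa\gamma/2$. Set $\delta=\rho+t$ and $d=2+\kappa(\rho-3t)$, and call $P$ the left-hand side of \eqref{cal}.

Consider case \eqref{Q1}. On substituting $x=(j+y)/a$ we obtain
\begin{equation}\label{P}
P=\frac{(j-j_0s)^2}{a}+\Xi s^2+Dy^2+\theta ys,
\end{equation}
where
\begin{gather*}
j_0=\tfrac12\big[(\Lambda-2\mu\rho)a-\mu\kappa(1-\rho^2)\big]=\gamma a-\tfrac12\mu\delta d,\qquad
\Xi=\gamma+2\mu\delta-\frac{j_0^2}a,\\
\theta=\mu\kappa(1-\rho^2)\Big(\frac1{1+\kappa\rho}-\frac1{1-\kappa|\rho|}\Big).
\end{gather*}
The second expression for $j_0$ follows from $4t=\kappa(1+3t^2)$. Since $\gamma a=1+\kappa\gamma\delta$ and $\gamma d=4-2\gamma+\kappa\gamma\delta$, the choice of $\mu$ cancels the term of $\Xi$ that is linear in $\delta$, and
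\[
\Xi=\mu\delta^2\Big(\kappa\gamma-\frac{\mu d^2}{4a}\Big).
\]
Next, $4a-d^2=\kappa\big(12t-\kappa(\rho-3t)^2\big)\ge0$, because $(1+3t)^2\le3(1+3t^2)$ for $t\le\frac13$. Hence
\[
\Xi\ge\mu\delta^2(\kappa\gamma-\mu)\ge\mu^2\delta^2 .
\]
If $\rho\le0$, then $\theta=0$. If $\rho>0$, then $D\ge1$ and $|\theta|\le2\mu\rho\le2\mu\delta$. In either event $P\ge0$ by \eqref{P}.

In case \eqref{Q2}, formula \eqref{P} still holds for $y=0$, and $|\delta|\ge\frac16$. Therefore
\[
P\ge c(x^2+s^2)-C|y|(|x|+|s|)+Ly^2,
\]
with $c$ and $C$ independent of $L$. This is nonnegative for large $L$. \qed

\medskip
We fix such an $L$. The following classical properties of a $p$-harmonic map $\bu$ will be used; see \cite{Uh,To,AF,Ha}, and \cite{Mo} for analyticity.

\smallskip
\noindent(a) There exists $\delta_0>0$ such that $\|\nabla\bu\|_{C^{\delta_0}(B_{1/2})}\le C\|\nabla\bu\|_{L^p(B_1)}$, and $\bu$ is real-analytic outside its critical set $Z=\{\nabla\bu=0\}$. Consequently, a sequence of $p$-harmonic maps that is locally bounded in $C^1$ has a subsequence converging in $C^1_{\rm loc}$ to a $p$-harmonic map. All derivatives converge locally uniformly outside the critical set of the limit.

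\smallskip
\noindent(b) Given a disc $B\Subset\Omega$ and $\varepsilon>0$, let $\bu_\varepsilon$ minimize $\int_B(\varepsilon+|\nabla\cdot|^2)^{p/2}$ with the boundary values of $\bu$. Then $\bu_\varepsilon$ is real-analytic in $B$, and $\bu_\varepsilon\to\bu$ as $\varepsilon\to0$, in the sense described in (a).

\smallskip
\noindent(c) The maximum of $|\nabla\bu|$ over a closed disc in $\Omega$ is attained on its boundary.

\smallskip
We identify $\R^2$ with $\C$, so that $\nabla\varphi=2\varphi_{\bar z}$ for real functions $\varphi$. The dot denotes the scalar product in $\R^2$, and $(\cdot,\cdot)$ the complex \emph{bilinear} product in $\C^N$.

By a \emph{regular map} we mean either a non-constant map $\bu_\varepsilon$ as in (b), or a $p$-harmonic map on a connected open set free of critical points. In the latter case we set $\varepsilon=0$. For a regular map $\bu$, let
\[
b=\frac{p-2}4\log(\varepsilon+|\nabla\bu|^2),\qquad V=e^{b}(\bu_{x_1}-i\bu_{x_2})\in\C^N .
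\]
When $\varepsilon=0$, the function $V$ is $\bV(\nabla\bu)$ in complex notation. The system $\dv(e^{2b}\nabla\bu)=0$ is equivalent to
\begin{equation}\label{vekua}
V_{\bar z}=-b_z\overline V .
\end{equation}
The same equation is satisfied by $w_\be=(\be,V)$ for every $\be\in\R^N$. By \eqref{vekua}, the first non-zero term in the Taylor series of $V$ at a zero $z_0$ is a multiple of a power of $z-z_0$. Hence the zeros of $V$ are isolated, and
\begin{equation}\label{nearzero}
|\nabla V|\le C|V|/|z-z_0|\qquad\text{near }z_0.
\end{equation}
Likewise, unless $w_\be\equiv0$, the zeros of $w_\be$ are isolated and have positive index.

Where $V\ne0$, let $\sigma_1\ge\sigma_2\ge0$ be the singular values of the $N\times2$ matrix with columns ${\rm Re}\,V$ and ${\rm Im}\,V$. Define
\[
m=\log|V|,\qquad \ell=\log(\sigma_1+\sigma_2),\qquad \zeta=e^{-2\ell}(V,V),\qquad \tau=|\zeta|=\frac{\sigma_1-\sigma_2}{\sigma_1+\sigma_2},
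\]
and $h=\frac12\log(1+\tau^2)$. These functions are locally Lipschitz, since $\sigma_1+\sigma_2$ is a norm, and their gradients are bounded by $C|\nabla V|/|V|$. Furthermore,
\[
m=\ell+h-\tfrac12\log2,\qquad \nabla b=k\nabla m,
\]
where $k$ is a function with values between $0$ and $\kappa$, and $k=\kappa$ if $\varepsilon=0$. The map $TX=\overline{\zeta X}$ is a symmetric endomorphism of $\R^2$ with eigenvalues $\pm\tau$. The main object of the proof is the vector field
\begin{equation}\label{J}
J=\nabla\ell+T\nabla b=(I+kT)\nabla m-\nabla h .
\end{equation}

\begin{lemma}\label{current}
Let $\bu$ be a regular map. Denote by $\mathcal G$ the standard Gaussian measure on $\R^N$, and by $\mathcal Z_\be$ the sum of the Dirac masses at the zeros of $w_\be$, counted with their indices. Then
\begin{equation}\label{divJ}
\dv J=2\pi\int_{\R^N}\mathcal Z_\be\,d\mathcal G(\be)\ge0
\end{equation}
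in the sense of distributions. If $\eta$ is smooth and compactly supported in the plane, and $\nabla\eta$ is supported in the domain of $\bu$, then
\begin{equation}\label{avg}
\int J\cdot\nabla\eta=\int_{\R^N}\int(-i\nabla\arg w_\be)\cdot\nabla\eta\;d\mathcal G(\be).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} We have $w_\be\not\equiv0$ for every $\be$ outside a proper subspace. For such an $\be$, dividing the equation for $w_\be$ by $w_\be$ gives
\begin{equation}\label{Je}
\nabla\log|w_\be|+\frac{\overline{w_\be}}{w_\be}\,\overline{\nabla b}=-i\nabla\arg w_\be .
\end{equation}
The right-hand side is locally integrable, and its divergence is $2\pi\mathcal Z_\be$.

Fix a point where $V\ne0$, and write $\zeta=\tau e^{i\Theta}$. The real and imaginary parts of $e^{-i\Theta/2}V$ are orthogonal and have lengths $\sigma_1$ and $\sigma_2$. Hence $w_\be$ has the same law as $\frac12e^{\ell+i\Theta/2}(\xi+\tau\bar\xi)$, where $\xi$ is a standard Gaussian variable in $\R^2=\C$. The variable $\omega=\bar\xi/\xi$ is uniformly distributed on the unit circle. The mean values of $\log|1+\tau\omega|$ and of $(\omega+\tau)/(1+\tau\omega)$ are $0$ and $\tau$, respectively. Thus
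\[
\int\log|w_\be|\,d\mathcal G=\ell+{\rm const},\qquad \int\frac{\overline{w_\be}}{w_\be}\,d\mathcal G=\bar\zeta .
\]
Now test \eqref{Je} with $\nabla\eta$, move the derivative from $\log|w_\be|$ onto $\nabla\eta$, and integrate in $\be$. Fubini's theorem applies, since $\int\big|\log|w_\be|\big|\,d\mathcal G\le|m|+C$ and $m$ is locally integrable. This proves \eqref{avg}, and \eqref{divJ} follows. \qed

\medskip
Next, set
\[
G(\tau)=\int_0^\tau\frac{s^3\,\Gamma(s)}{(1+s^2)^2}\,ds,\qquad v=\ell-2G(\tau),
\]
so that $|v-m|\le C$. Let $x_\pm$ and $y_\pm$ be the components of $\nabla m$ and $\nabla h$ in an orthonormal frame in which $T={\rm diag}(\tau,-\tau)$, and define
\[
q=Q(\tau,k;x_+,y_+)+Q(-\tau,k;x_-,y_-).
\]
By Lemma \ref{alg}, $q$ is comparable to $|\nabla m|^2+|\nabla h|^2$.

\begin{lemma}\label{hopf}
Let $\bu$ be a regular map. In the set $\{V\ne0\}$ one has
\begin{equation}\label{hopf1}
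2\zeta_{\bar z}+2\zeta J+(1-\tau^2)\overline{\nabla b}=0 ,
\end{equation}
and there exists a vector field $Y$ such that
\begin{equation}\label{hopf2}
q=\nabla v\cdot J+\dv Y,\qquad |J|+|Y|+|\nabla v|\le C\sqrt q .
\end{equation}
\end{lemma}

\noindent{\bf Proof.} By \eqref{vekua}, $(V,V)_{\bar z}=-2b_z|V|^2$. Since $(V,V)=e^{2\ell}\zeta$ and $|V|^2=\frac12e^{2\ell}(1+\tau^2)$, this reads
\[
2\zeta_{\bar z}+2\zeta\nabla\ell+(1+\tau^2)\overline{\nabla b}=0 .
\]
Substituting $\nabla\ell=J-\bar\zeta\,\overline{\nabla b}$ gives \eqref{hopf1}. Where $\zeta=\tau e^{i\Theta}\ne0$, equation \eqref{hopf1} is equivalent to
\begin{equation}\label{hopf3}
-i\tau\nabla\Theta=\nabla\tau+2\tau J+\frac{1-\tau^2}{\tau}\,T\nabla b .
\end{equation}
Let $Y=-iG(\tau)\nabla\Theta$, with $Y=0$ where $\tau=0$. Since $G(\tau)=O(\tau^4)$, the form $G(|\zeta|)\,d\arg\zeta$ is of class $C^1$ in the closed unit disc. Up to a rotation, $Y$ is its pull-back under the Lipschitz map $\zeta$. Therefore $\dv Y=G'(\tau)\nabla\tau\cdot(-i\nabla\Theta)$, where the right-hand side is understood to vanish on $\{\tau=0\}$. By \eqref{hopf3} and the identity $\nabla h=\tau\nabla\tau/(1+\tau^2)$,
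\[
\dv Y=2\nabla G(\tau)\cdot J+\Gamma(\tau)\Big(|\nabla h|^2+\frac{1-\tau^2}{1+\tau^2}\,k\,\nabla h\cdot T\nabla m\Big).
\]
Adding $\nabla v\cdot J=(\nabla m-\nabla h)\cdot J-2\nabla G(\tau)\cdot J$ and comparing with \eqref{Q} yields the identity in \eqref{hopf2}. The bounds follow from \eqref{J} and \eqref{hopf3}, because $\tau|\nabla\tau|\le2|\nabla h|$. \qed

\begin{lemma}\label{energy}
There exists $c_0\in(0,1]$ with the following property. Let $\bu_\varepsilon$ be a regular map in a disc $B$, with $\varepsilon>0$, and let $\eta\in C_c^\infty(B)$. Let $\psi$ be a $C^2$ function on a half-line containing the values of $v$ in the support of $\eta$. Assume that $\psi\ge0$, $|\psi''|\le c_0\psi'$ and $\psi(-\infty)=\psi'(-\infty)=0$. Then
\begin{equation}\label{en}
\int\eta^2\psi'(v)\,q\le-2\int\big(\psi(v)J+\psi'(v)Y\big)\cdot\nabla(\eta^2).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Suppose first that $V\ne0$ in the support of $\eta$. By \eqref{divJ}, $\int J\cdot\nabla(\eta^2\psi(v))\le0$. Testing \eqref{hopf2} with $\eta^2\psi'(v)$ thus gives
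\[
\int\eta^2\psi'(v)\,q\le-\int\big(\psi(v)J+\psi'(v)Y\big)\cdot\nabla(\eta^2)-\int\eta^2\psi''(v)\,Y\cdot\nabla v .
\]
The last term can be absorbed if $c_0$ is small. In general, multiply $\eta$ by a standard cutoff that vanishes in discs of radius $r$ about the finitely many zeros of $V$ in its support. By \eqref{nearzero} and the behavior of $\psi$ at $-\infty$, the additional terms tend to $0$ with $r$. \qed

\medskip
We return to an arbitrary $p$-harmonic map $\bu$, with critical set $Z$. The quantities above are defined in $\Omega\setminus Z$. We call a function $\eta$ \emph{admissible} if it is smooth, $0\le\eta\le1$, its support lies in a disc compactly contained in $\Omega$, and the support of $\nabla\eta$ does not meet $Z$.

\begin{lemma}\label{measure}
Let $\bu$ be a non-constant $p$-harmonic map in $\Omega$.
\par\noindent{\rm (i)} For every $z_0\in\Omega$ and a.e. $r<{\rm dist}(z_0,\partial\Omega)$, the circle $\partial B_r(z_0)$ does not meet $Z$.
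\par\noindent{\rm (ii)} There exists a unique nonnegative Radon measure $\nu$ in $\Omega$ such that
\begin{equation}\label{nu}
\int\eta\,d\nu=-\int J\cdot\nabla\eta\qquad\text{for every admissible }\eta .
\end{equation}
\par\noindent{\rm (iii)} For every admissible $\eta$ and every $l\in\R$,
\begin{equation}\label{level}
\int_{\{\eta=1\}\cap\{l<m<l+1\}}|\nabla m|^2\le C\int\eta^2d\nu+C\int\min\{1,e^{c_0(l-m)}\}\,|\nabla\eta|\,\frac{|\nabla V|}{|V|}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} \emph{Part (i).} Let $B'\Subset B\Subset\Omega$ be concentric discs such that $\bu$ is not constant in $B'$, and let $\bu_\varepsilon$ be as in (b). Fix $\eta\in C_c^\infty(B)$ with $\eta=1$ in $B'$. Choose $K$ so that $m_\varepsilon$ and $v_\varepsilon$ do not exceed $K-2/c_0$ in the support of $\eta$, for small $\varepsilon$.

Apply Lemma \ref{energy} with $\psi(s)=1/(K-s)$. The left-hand side of \eqref{en} is finite by \eqref{nearzero}. Hence, by the Cauchy--Schwarz inequality,
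\[
\int_{B'}|\nabla\log(K-m_\varepsilon)|^2\le C\int|\nabla\eta|^2 .
\]
The functions $\log(K-m_\varepsilon)$ are uniformly bounded near any point where $\nabla\bu\ne0$. By the Poincar\'e inequality they are bounded in $W^{1,2}(B')$, and so $\log(K-m)\in W^{1,2}(B')$. This function is continuous with values in $(-\infty,\infty]$. It is therefore finite on almost every circle concentric with $B'$. In particular, $\bu$ is not constant in any open subset of $B'$. Since $\Omega$ is connected, the same holds in $\Omega$, and the argument applies to every disc.

\emph{Part (ii).} By (b) and \eqref{J}, $J_\varepsilon\to J$ weakly$^*$ in $L^\infty_{\rm loc}(B\setminus Z)$. By Part (i), every compact subset of $B$ lies in $\{\eta=1\}$ for some admissible $\eta$ supported in $B$. The nonnegative measures $\nu_\varepsilon=\dv J_\varepsilon$ are thus locally bounded in $B$, and any weak$^*$ limit fulfills \eqref{nu} in $B$. Applied to radial functions, \eqref{nu} determines $\nu(B_r(z_0))$ for every $z_0$ and a.e. $r$. Hence $\nu$ is unique, and the measures obtained in different discs agree where they overlap.

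\emph{Part (iii).} Apply Lemma \ref{energy} with $\psi(s)=(1+e^{c_0(l-s)})^{-1}$. We have $\psi'\le1-\psi\le\min\{1,e^{c_0(l-s)}\}$, and $\psi'(v_\varepsilon)\ge c$ where $|m_\varepsilon-l|\le2$. Moreover,
\[
-\int\psi(v_\varepsilon)J_\varepsilon\cdot\nabla(\eta^2)=\int\eta^2d\nu_\varepsilon+\int(1-\psi(v_\varepsilon))J_\varepsilon\cdot\nabla(\eta^2).
\]
Let $\varepsilon\to0$ and use Fatou's lemma. \qed

\medskip
By \eqref{nu}, the right-hand side of \eqref{level} never exceeds $C\int|\nabla\eta||\nabla V|/|V|$. This quantity is invariant under dilations and under multiplication of $\bu$ by a constant. Also, if $p$-harmonic maps $\bu_i$ converge as in (a) to a non-constant map $\bu$, then
\begin{equation}\label{stab}
\int\eta\,d\nu_i\to\int\eta\,d\nu\qquad\text{for every $\eta$ admissible for $\bu$.}
\end{equation}

\begin{lemma}\label{doubling}
Let $\bu$ be a non-constant $p$-harmonic map near $\overline{B_{4r}}$. Assume that
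\begin{equation}\label{K}
\int_{B_{4r}\cap\{l<m<l+1\}}|\nabla m|^2\le K\qquad\text{for every }l\in\R .
\end{equation}
Then $\sup_{B_{2r}}|V|\le C\sup_{B_r}|V|$, with $C$ depending only on $K$.
\end{lemma}

\noindent{\bf Proof.} Let $l_1=\sup_{B_r}m$, which is finite by Lemma \ref{measure}, and let $d=\sup_{B_{2r}}m-l_1$. The Lipschitz function $w=\min\{(m-l_1)_+,d\}$ vanishes in $B_r$, and $\int_{B_{4r}}|\nabla w|^2\le K(d+1)$. By (c), $w$ attains the value $d$ on every circle of radius between $2r$ and $4r$. The Poincar\'e inequality in $B_{4r}$, and the Sobolev inequality on one of these circles, yield $d^2\le C\int_{B_{4r}}|\nabla w|^2$. Hence $d\le C(K+1)$. \qed

\medskip
Given $z_0$ and $r$, we call \emph{rescaled map} the multiple of $\bu(z_0+r\,\cdot)-\bu(z_0)$ normalized by $\sup_{B_1}|V|=1$.

\begin{lemma}\label{atoms}
Let $z_0$ be a critical point of a non-constant $p$-harmonic map $\bu$. Then $\nu(\{z_0\})\ge2\pi$. Moreover, $z_0$ is an isolated critical point, and \eqref{main2} holds near $z_0$.
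\end{lemma}

\noindent{\bf Proof.} By Lemma \ref{measure}, condition \eqref{K} holds in a disc about $z_0$. By Lemma \ref{doubling} and (a), every sequence of radii tending to $0$ has a subsequence along which the rescaled maps converge. The limit is a non-constant $p$-harmonic map in $\C$, with a critical point at $0$. By \eqref{stab}, its measure is $\nu(\{z_0\})\delta_0$. In the next two paragraphs, $V$, $m$ and $J$ refer to this limit.

We first show that $\nu(\{z_0\})>0$. Otherwise the measure of the limit vanishes. Choose a circle $\partial B_R$ free of critical points, and an admissible $\eta$ equal to $1$ in $B_R$. Summing \eqref{level} over the integers $l\le\sup_{B_R}m$ shows that the Dirichlet integrals of the functions $\max\{m,-i\}$ in $B_R$ are bounded uniformly in $i$. By (a), however, $\max\{m,-i\}=-i$ in a disc $B_{r_i}$ with $\log(R/r_i)\le Ci$. On $\partial B_R$ these functions are bounded from below uniformly in $i$. Their Dirichlet integrals are thus at least $2\pi(i-C)^2/(Ci)$, a contradiction.

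Next we show that $\nu(\{z_0\})\in2\pi\mathbb Z$. Let $U$ be an open annulus about $0$ free of critical points. Then $\dv J=0$ in $U$. Let $E_0$ be the proper subspace of those $\be$ for which $w_\be\equiv0$ in $U$. If $\be\notin E_0$, then $w_\be$ has no zero in $U$. Indeed, such a zero would have positive index, and would persist under small perturbations of $\be$, against \eqref{divJ}. The winding number of $w_\be$ along $U$ is therefore locally constant in $\R^N\setminus E_0$. It is also unchanged when $\be$ is replaced by $-\be$, and hence it is a fixed integer. By \eqref{avg} and \eqref{nu}, $\nu(\{z_0\})$ equals $2\pi$ times this integer.

We have proved that every critical point of every non-constant $p$-harmonic map carries mass at least $2\pi$. Since $\nu$ is locally finite, critical points are isolated. Moreover, the limits above have no critical point other than $0$. By (a), the rescaled maps converge with all derivatives in $\{\frac12\le|z|\le2\}$. The sequence of radii was arbitrary, so \eqref{main2} follows. \qed

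\medskip
The sharp exponent enters through the next lemma. We denote by $\overline m(r)$ the mean value of $m$ on $\partial B_r$.

\begin{lemma}\label{growth}
Let $0\le r_0<r_1\le\infty$, and let $\bu$ be a $p$-harmonic map in $B_{r_1}$. Assume that
\[
V\ne0,\qquad |\nabla V|\le K|V|/|z|,\qquad \pi\le\nu(B_{|z|})\le K\qquad\text{for }r_0<|z|<r_1 .
\]
Then there exists $C=C(p,N,K)$ such that, if $2r_0<r<R<r_1/2$,
\begin{equation}\label{gr}
\overline m(R)-\overline m(r)\ge\int_r^R\Big(\Lambda-\frac{2\pi(\Lambda-\gamma_p)}{\nu(B_s)}\Big)\frac{ds}s-C .
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Let $E=z/|z|^2=1/\bar z$, so that $\dv E=0$ and $E_{\bar z}=-E^2$. Multiply \eqref{hopf1} by $E$ and take real parts, to obtain
\[
\big[2T(J+E)+\kappa(1-\tau^2)\nabla m\big]\cdot E=-\dv(TE).
\]
Also, $\phi(\tau)\nabla h\cdot E=\dv(\Phi(\tau)E)$ for a function $\Phi\in C^1([0,1])$. Apply \eqref{cal} along each eigenvector of $T$, with $\rho=\pm\tau$ and with $s$ the corresponding component of $E$. Adding the two inequalities and using \eqref{hopf2} gives
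\begin{equation}\label{pointwise}
\nabla v\cdot J-\Lambda J\cdot E+(\Lambda-\gamma_p)|E|^2+\dv\big(Y-\mu TE+\Phi(\tau)E\big)\ge0 .
\end{equation}

We integrate \eqref{pointwise} over $U=B_R\setminus B_r$. All the vector fields involved are bounded by $C/|z|$, and all the terms by $C/|z|^2$. We may thus integrate by parts against a radial cutoff that equals $1$ in $U$ and vanishes outside $B_{2R}\setminus B_{r/2}$, at the cost of a bounded error. In particular, the integral of the divergence term is bounded.

Let $\overline v(s)$ be the mean value of $v$ on $\partial B_s$. Then $|v-\overline v|\le C$, and $\dv J=\nu$ has mass at most $K$. Hence $\int_U\nabla(v-\overline v)\cdot J$ is bounded as well. Finally, by \eqref{nu}, the flux of $J$ across $\partial B_s$ equals $\nu(B_s)$ for a.e. $s$. Altogether,
\[
\int_r^R\Big[\nu(B_s)\big(s\overline v'(s)-\Lambda\big)+2\pi(\Lambda-\gamma_p)\Big]\frac{ds}s\ge-C
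\]
for all $r<R$ in the given range. The function $1/\nu(B_s)$ is non-increasing and bounded by $1/\pi$. By the second mean value theorem, the inequality persists when the integrand is divided by $\nu(B_s)$. Since $|v-m|\le C$, inequality \eqref{gr} follows. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Let $x_0=0$ be a critical point. By Lemma \ref{atoms}, it is isolated and \eqref{main2} holds. Thus $|\nabla m|\le C/|z|$ near $0$, which gives the lower bound in \eqref{main1}. Lemma \ref{growth} applies with $r_0=0$ and a small $r_1$. Since $\nu(B_s)\ge2\pi$, the integrand in \eqref{gr} is at least $\gamma_p/s$. Hence $\overline m(r)\le\gamma_p\log r+C$ for small $r$. The oscillation of $m$ on $\partial B_r$ is bounded, and $|V|=|\nabla\bu|^{p/2}$. The upper bound in \eqref{main1} follows. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.} If $\bu-\bu(x_0)$ vanishes to infinite order, then so do the $L^p$ norms of $\nabla\bu$ on the discs about $x_0$, by the Caccioppoli inequality. By \eqref{main1}, $\bu$ is constant.

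Near a critical point, Theorem \ref{main} bounds the $j$-th derivatives of $\nabla\bu$, $\bA(\nabla\bu)$ and $\bV(\nabla\bu)$ by $C_j|x-x_0|^{s-j}$, with $s=\alpha_p,\beta_p,\gamma_p$, respectively. Elsewhere these fields are smooth. This proves the inclusions in (ii).

The map $r^{1+\alpha}(\cos2\theta,\sin2\theta)$, with $\alpha>0$, is $p$-harmonic exactly when $(1+\alpha)(1+(p-1)\alpha)=4$. For the map \eqref{extremal}, the three fields are odd and homogeneous, with degrees $\alpha_p,\beta_p,\gamma_p\in(0,3)\setminus\{1\}$. They are therefore not polynomials, and their regularity does not exceed their degree. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{liouville}.} Suppose that $\bu$ is not affine. By the rescaled form of the estimate in (a), $\sup_{B_R}|V|\to\infty$ as $R\to\infty$.

Since $V$ grows at most polynomially, there exist $R_i\to\infty$ such that $\sup_{B_{4R_i}}|V|\le C\sup_{B_{R_i}}|V|$. Along a subsequence, the corresponding rescaled maps converge in $B_4$ to a non-constant $p$-harmonic map. Choose $\eta$ admissible for this limit, with $\eta=1$ in $B_1$. The integrals $\int|\nabla\eta||\nabla V|/|V|$ for the rescaled maps are bounded. By \eqref{nu} and \eqref{level}, $\nu(\C)<\infty$, and \eqref{K} holds for every $r$ with a fixed $K$.

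Lemma \ref{doubling} now applies at all scales. Every sequence of radii tending to $\infty$ has a subsequence along which the rescaled maps converge to a non-constant $p$-harmonic map in $\C$. This limit has a critical point at $0$, and by \eqref{stab} its measure is $\nu(\C)\delta_0$. By Lemma \ref{atoms}, $\nu(\C)\ge2\pi$, and the limit has no other critical point. It follows from (a) that $V\ne0$ and $|\nabla V|\le C|V|/|z|$ for large $|z|$.

We may therefore apply Lemma \ref{growth} with $r_1=\infty$ and a large $r_0$. Since $\nu(B_s)\to\nu(\C)\ge2\pi$ as $s\to\infty$, it yields
\[
\liminf_{R\to\infty}\frac{\overline m(R)}{\log R}\ge\gamma_p .
\]
This contradicts the assumption, by which $m\le\frac p2\alpha\log(1+|z|)+C$. \qed

\section{Norm estimates}\label{norms}

Our starting point is the following result from \cite{DKS}; see also \cite{BCDKS}.

\medskip
\noindent{\bf Theorem A.} \emph{There exists $\beta_0=\beta_0(N,p)\in(0,1)$ such that the conclusion of Theorem \ref{schauder}, including inequality \eqref{sch}, holds for every $\beta\in(0,\beta_0]$.}

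\medskip
\noindent{\bf Proof of Theorem \ref{schauder}.} We may assume that $\beta>\beta_0$. By Theorem A, $\bA(\nabla\bu)$ is continuous. Set $\omega(r)=\osc_{B_r}\bA(\nabla\bu)$. By Theorem A, scaling and covering, it suffices to show that
\[
\omega(r)\le Cr^\beta\quad\text{for }0<r\le1,\qquad\text{whenever}\quad\omega(1)+[\bF]_{\beta;B_1}\le1 .
\]

Suppose that this fails. Then there exist normalized solutions, and radii $r_i\to0$, such that
\[
r_i^{-\beta}\omega_i(r_i)\to\infty,\qquad r^{-\beta}\omega_i(r)\le2r_i^{-\beta}\omega_i(r_i)\quad\text{for }r_i\le r\le1 .
\]
Dilate $B_{r_i}$ to $B_1$, and divide the stress and the datum by $\omega_i(r_i)$. We obtain solutions $\bu_i$ in $B_{1/r_i}$, with data $\bF_i$, such that $[\bF_i]_\beta\to0$. The fields $\mathbf Y_i=\bA(\nabla\bu_i)-\mathbf c_i$, where $\mathbf c_i=\bA(\nabla\bu_i(0))$, satisfy
\[
\osc_{B_1}\mathbf Y_i=1,\qquad \osc_{B_r}\mathbf Y_i\le2r^\beta\quad\text{for }1\le r\le1/r_i .
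\]
By Theorem A, a subsequence of $\mathbf Y_i$ converges locally uniformly to a non-constant, divergence-free field $\mathbf Y$ with $|\mathbf Y(x)|\le2(1+|x|)^\beta$.

If $\mathbf c_i\to\mathbf c$ along a subsequence, then $\mathbf c+\mathbf Y=\bA(\nabla\bu)$ for a non-affine $p$-harmonic map $\bu$ in $\R^2$. Since $\beta/(p-1)<\alpha_p$, this contradicts Theorem \ref{liouville}.

Otherwise $|\mathbf c_i|\to\infty$, and we may assume that $\mathbf c_i/|\mathbf c_i|\to\mathbf c$. The gradients
\[
|\mathbf c_i|^{2-p'}\big(\bA^{-1}(\mathbf c_i+\mathbf Y_i)-\bA^{-1}(\mathbf c_i)\big)
\]
converge locally uniformly to $D\bA^{-1}(\mathbf c)\mathbf Y$, which is therefore a gradient $\nabla\mathbf w$. The map $\mathbf w$ solves a strongly elliptic system with constant coefficients in $\R^2$, and $\nabla\mathbf w$ grows sublinearly. Hence $\mathbf Y$ is constant, again a contradiction. \qed

\medskip
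The next theorem extends the result of \cite{ATU} to systems. Its exponent is optimal, as shown by the function $|x|^{p'}$.

\begin{theorem}\label{cpp}
Let $p>2$, $N\ge1$ and $\bff\in L^\infty_{\rm loc}(\Omega;\R^N)$, where $\Omega\subset\R^2$. Every local weak solution to $-\dv\bA(\nabla\bu)=\bff$ belongs to $C^{1,\frac1{p-1}}_{\rm loc}(\Omega)$.
\end{theorem}

\noindent{\bf Proof.} Let $\alpha=1/(p-1)$, and note that $\alpha<\alpha_p<1$. In any disc $B_r\Subset\Omega$ one can write $\bff=-\dv\bF$ with $[\bF]_{\beta_0;B_r}\le Cr^{1-\beta_0}\|\bff\|_{L^\infty(B_r)}$. Thus Theorem A applies, and $\nabla\bu$ is continuous. Let $\omega(r)=\osc_{B_r}\nabla\bu$. We claim that $\omega(r)\le Cr^\alpha$ for $r\le1$, whenever $\omega(1)+\|\bff\|_{L^\infty(B_1)}\le1$.

If not, select radii $r_i$ and rescale as in the previous proof. The data are multiplied by $(r_i^{-\alpha}\omega_i(r_i))^{1-p}$. We obtain solutions with $\|\bff_i\|_{L^\infty}\to0$ and
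\[
\osc_{B_1}\nabla\bu_i=1,\qquad \osc_{B_r}\nabla\bu_i\le2r^\alpha\quad\text{for }1\le r\le1/r_i.
\]
Let $\xi_i=\nabla\bu_i(0)$. If $\xi_i$ is bounded along a subsequence, Theorem A yields a non-affine $p$-harmonic limit whose gradient grows at most like $|x|^\alpha$. This contradicts Theorem \ref{liouville}.

If $|\xi_i|\to\infty$, the fields $|\xi_i|^{2-p}(\bA(\nabla\bu_i)-\bA(\xi_i))$ are locally bounded. They are locally equicontinuous by Theorem A, and their divergence tends to $0$, since $p>2$. Hence a subsequence of $\nabla\bu_i-\xi_i$ converges locally uniformly to the gradient of a solution to a strongly elliptic system with constant coefficients. This gradient is non-constant and grows sublinearly, which is impossible. \qed

\medskip
We conclude with a linear decay estimate for $\bV(\nabla\bu)$, which is the quantitative counterpart of the inequality $\gamma_p>1$.

\begin{theorem}
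Let $N\ge1$ and $p\in(1,\infty)$. There exists $C=C(N,p)$ such that every $p$-harmonic map in $\Omega\subset\R^2$ satisfies
\[
|\nabla\bV(\nabla\bu)(x)|\le\frac CR\osc_{B_R(x)}\bV(\nabla\bu)\qquad\text{whenever }B_R(x)\Subset\Omega .
\]
\end{theorem}

\noindent{\bf Proof.} We may assume that $x=0$, $R=1$ and $p\ne2$. Let $\omega(r)=\osc_{B_r}V$. If $V(0)=0$, then $\nabla V(0)=0$ by \eqref{main1}. Assume that $V(0)\neq0$.

If $\omega(r)\le\frac12|V(0)|$, then the derivatives of $\bu$ solve in $B_{r/2}$ a uniformly elliptic linear system. Its coefficients are H\"older continuous, with scale invariant bounds, by (a). Linear Schauder estimates give $|\nabla V(0)|\le C\omega(r)/r$. This settles the case when $\omega(1)\le\frac12|V(0)|$. In the remaining case, choose $r_0<1$ with $\omega(r_0)=\frac12|V(0)|$. It suffices to show that $\omega(r_0)/r_0\le C\omega(1)$.

Suppose that this fails along a sequence of maps. Let $r_i\in[r_0,1]$ maximize $\omega_i(r)/r$, so that $r_i\to0$. After dilating $B_{r_i}$ to $B_1$ and dividing $V$ by $\omega_i(r_i)$, we have $|V_i(0)|\le2$, $\osc_{B_1}V_i=1$, and $\osc_{B_r}V_i\le r$ for $1\le r\le1/r_i$. By (a), a subsequence converges to a non-affine $p$-harmonic map in $\R^2$ with $|V(z)|\le3+|z|$. Since $\gamma_p>1$, this contradicts Theorem \ref{liouville}. \qed

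\end{document}
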